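\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{fact}[thm]{Fact}
\newtheorem{facts}[thm]{Facts}
\newtheorem{question}[thm]{Question}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}%
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\germ}{germ}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\title{Hyperdefinable Groups from Group Configurations in Simple Theories}
\author{Claude}
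\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every group configuration in a simple theory comes from a faithful transitive action of a hyperdefinable group. In this generality only an almost hyperdefinable group was known to exist; a hyperdefinable group had been obtained under extra hypotheses such as $4$-amalgamation. As a consequence, every nontrivial one-based simple theory has an unbounded hyperdefinable group.
\end{abstract}
\maketitle

\section{Introduction}

The group configuration theorem originates in Zilber's work on totally categorical theories and was proved for all stable theories by Hrushovski \cite{H}; see \cite[Chapter 5]{P}. It concerns six elements which depend on one another in the same way as
$$g,\quad h,\quad g\cdot h,\quad u,\quad u\cdot g,\quad u\cdot g\cdot h$$
do when $g,h$ are generic in a group and $u$ is generic in a set on which the group acts. The theorem says that a group action is always responsible for such a pattern, and it is the principal source of groups in geometric stability theory. Our aim is to prove it for all simple theories.

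In a simple theory canonical bases are hyperimaginaries \cite{HKP}. The group one expects is therefore \emph{hyperdefinable}, that is, it lives on the quotient of a type-definable set by a type-definable equivalence relation. The obstacle is the failure of stationarity. Ben Yaacov \cite{B} developed germs of generic correspondences in simple theories, but the composite of two germs is a set of germs, so that one obtains only a polygroup chunk. Ben Yaacov, Toma\v{s}i\'c and Wagner \cite{BTW1,BTW2} made the product single-valued by adding a parameter and dividing by the transitive closure of a type-definable relation. The result is an \emph{almost} hyperdefinable group, in which equality is an increasing union of type-definable relations. Toma\v{s}i\'c and Wagner \cite{TW} recovered the action in the same category. For finite tuples in an $\omega$-categorical theory such unions are definable, but in general the elements of these groups were not known to be hyperimaginaries. Later, de Piro, Kim and Millar \cite{dPKM} constructed a hyperdefinable group under the assumption of $4$-amalgamation, and Kim \cite{K} recovered the action under that assumption. However, $4$-amalgamation fails even in theories of SU-rank one, such as that of the generic tetrahedron-free $3$-hypergraph. These papers leave open whether a hyperdefinable group always exists, and to our knowledge the problem has remained open even for one-based theories. We show that no extra hypothesis is needed: over a model independent from it, every group configuration in a simple theory is interbounded, term by term, with the configuration of a faithful transitive action of a hyperdefinable group (Theorem \ref{T:main}).

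Our approach resembles the method by which Ealy and Goldbring \cite{EG} control imaginaries in the Urysohn sphere. Following Lascar, they locate a \emph{weak code} for an imaginary by intersecting algebraically closed sets. The decisive point is that a predicate defined over each of two finite sets is invariant under the group generated by the two pointwise stabilizers, and this group is very large by a result of Melleray. We consider the set of germs which occur in the composite of a word of independent correspondences. These germs have a common base, which is an intersection of boundedly closed sets. The set of germs is unchanged if the word is moved by an automorphism fixing that base. It is also unchanged if only the first two letters are moved, by an automorphism fixing the base of their own composite. By the independence theorem, these two kinds of moves suffice to align the word with any shorter word with which it shares a germ. It follows that two words of length six which share one germ share all of them. The composite of such a word is then a hyperimaginary, each of its germs provides a weak code for it, and these hyperimaginaries form a group chunk.

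The paper is arranged as follows. Section 2 collects the facts about simple theories that we use. Section 3 develops germs and their composition, and Section 4 studies the germs attached to a group configuration. These two sections rework ideas from \cite{H,B,BTW2}, and we give full proofs in the form that we need. Section 5 contains the main new argument. In Section 6 we construct the group and its action, and in Section 7 we apply the theorem to one-based theories.

The only prerequisite is the calculus of forking for hyperimaginaries, for which our reference is \cite{W}.

\section{Model Theoretic Preliminaries}

In this section, we fix notation, state the results that we quote, and define group configurations. Throughout, $T$ is a complete simple theory. All elements are hyperimaginaries of a monster model, and all parameter sets are small. Any parameter set is interdefinable with a single element. Juxtaposition denotes a union or a tuple; group operations are always written with a dot.

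We write $a\in\dcl(B)$ if the automorphisms fixing $B$ pointwise fix $a$, and $a\in\bdd(B)$ if $a$ has a bounded orbit under them. As usual, $\bdd(B)$ is treated as a small set by keeping only its countable hyperimaginaries; this does not change its pointwise stabilizer. A set $B$ is \emph{closed} if $B=\bdd(B)$. Two elements $a,a'$ are \emph{interbounded over $B$} if $\bdd(Ba)=\bdd(Ba')$. To \emph{move} an object \emph{over $B$} is to apply to it an automorphism fixing $B$ pointwise. We use symmetry, transitivity and extension for forking without comment, as well as the fact that $C\ind_BD$ implies $\bdd(BC)\cap\bdd(BD)=\bdd(B)$.

\begin{facts}[\cite{HKP}; {\cite[Chapter 3]{W}}]\label{F:simple}
\
\begin{enumerate}
\item (Independence theorem) Suppose that $B$ is closed, $C\ind_BD$, $e_1\equiv_Be_2$, $e_1\ind_BC$ and $e_2\ind_BD$. Then there is $e\ind_BCD$ with $e\equiv_{BC}e_1$ and $e\equiv_{BD}e_2$.
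\item Let $\Cb(u/B)$ be the bounded closure of the canonical base of $\tp(u/\bdd(B))$. For $D\subseteq\bdd(B)$, we have $u\ind_DB$ if and only if $\Cb(u/B)\subseteq\bdd(D)$, and in that case $\Cb(u/B)=\Cb(u/D)$. Moreover, $\Cb(u/B)$ is bounded over any infinite Morley sequence in $\tp(u/\bdd(B))$.
\item If $p$ is a complete type over a model $M$ and $v$ ranges over a fixed hyperimaginary sort, then the condition ``$u\models p$ and $u\ind_Mv$'' is type-definable over $M$.
\end{enumerate}
\end{facts}

\begin{lemma}\label{L:cb}
Suppose that $A\subseteq D\subseteq\bdd(B)$ and $u\ind_AB$.
\begin{enumerate}
\item If $v\in\bdd(Du)$, then $\Cb(uv/B)=\Cb(uv/D)\subseteq\bdd(D)$.
\item If $v\in\bdd(Bu)$ and $\Cb(uv/B)\subseteq\bdd(D)$, then $v\in\bdd(Du)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $u\ind_DB$, whence $uv\ind_DB$. In (2) we have $uv\ind_DB$, whence $v\ind_{Du}B$.
\end{proof}

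Let $G$ be a group which is hyperdefinable over $A$, and let $B\supseteq A$. An element $g\in G$ is \emph{generic over $B$} if $(h\cdot g)\ind_ABh$ for every $h\in G$ with $h\ind_Bg$.

\begin{fact}[{\cite[Section 4.3]{W}}]\label{F:generic}
Generic elements over $B$ exist. They are closed under inversion and under left and right translation by elements of $G\cap\dcl(B)$. An element $g$ is generic over $B$ if and only if it is generic over $A$ and $g\ind_AB$.
\end{fact}

\begin{fact}[Group chunk theorem, {\cite[Theorem 4.7.1]{W}}]\label{F:chunk}
Work over a model $M$. Let $X$ be a nonempty hyperdefinable set, and let $*$ be a map with type-definable graph from the independent pairs of elements of $X$ to $X$. Suppose that:
\begin{enumerate}
\item if $\xi\ind\eta$, then $\xi*\eta$ is independent from each of $\xi$ and $\eta$;
\item if $\xi,\eta,\zeta$ are independent, then $(\xi*\eta)*\zeta=\xi*(\eta*\zeta)$;
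\item if $\xi\ind\eta$, then there are $\zeta,\zeta'\in X$, each independent from each of $\xi$ and $\eta$, with $\xi*\zeta=\eta=\zeta'*\xi$.
\end{enumerate}
Then there are a hyperdefinable group $G$ and a hyperdefinable bijection from $X$ onto the set of generic elements of $G$ which takes $*$ to multiplication.
\end{fact}

\begin{df}\label{D:config}
A \textbf{group configuration over $A$} is a tuple $(a,b,c,x,y,z)$ such that:
\begin{enumerate}
\item any two of $a,b,c$ are independent over $A$, and the third is bounded over them together with $A$;
\item each of $x,y,z$ is independent from $abc$ over $A$, and $x\ind_Ay$;
\item $x,y$ are interbounded over $Aa$, $y,z$ over $Ab$, and $x,z$ over $Ac$;
\item over $A$, the elements $a$, $b$, $c$ are interbounded with $\Cb(xy/Aa)$, $\Cb(yz/Ab)$, $\Cb(xz/Ac)$ respectively.
\end{enumerate}
\end{df}

\begin{rmks}\label{R:config}
\
\begin{enumerate}
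\item The customary definition asks for all pairs and all non-collinear triples to be independent. That implies the independence conditions above.
\item Condition (4) is the usual normalization. If only (1)--(3) hold, then replacing $a,b,c$ by the three canonical bases gives a group configuration, by Lemma \ref{L:cb}.
\item A group configuration over $A$ remains one over any $B\supseteq A$ which is independent from it over $A$. The definition is symmetric under exchanging $x$ with $y$ and $b$ with $c$ simultaneously.
\end{enumerate}
\end{rmks}

\section{Basic Properties of Germs}

In this section, we set up a version of the calculus of germs from \cite{B}. We fix a model $M$ and suppress it from the notation. Thus all types, closures and independences are over $M$, and all parameter sets contain $M$.

\begin{df}
A \textbf{point} is an element $x$ with $\dcl(x)=\bdd(x)$. A pair of points $(x,y)$ is \textbf{linked over $B$} if $x\ind B$, $y\ind B$, and $x,y$ are interbounded over $B$. In that case we set
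$$\germ(x,y/B):=(C,\tp(xy/C)),\qquad\text{where }C=\bdd(M\cup\Cb(xy/B)).$$
A \textbf{germ} is a pair $f$ of this form. Its \textbf{base} is $B_f:=C$, its \textbf{source} is $\tp(x)$, its \textbf{target} is $\tp(y)$, and its \textbf{inverse} is $f^{-1}:=\germ(y,x/B)$. We write $f(x',y')$ to mean that $x'y'\equiv_Cxy$.
\end{df}

When a germ occurs in a closure or an independence statement, it stands for its base. Automorphisms act on germs, and an automorphism fixing $B_f$ pointwise fixes $f$. Since a point is interdefinable with a closed set, the independence theorem holds over any point.

\begin{lemma}\label{L:base}
\
\begin{enumerate}
\item Suppose that $(x,y)$ is linked over $B$, that $B\subseteq\bdd(B')$, and that $x\ind B'$ or $y\ind B'$. Then $(x,y)$ is linked over $B'$ and $\germ(x,y/B')=\germ(x,y/B)$.
\item If $f(x,y)$, $B_f\subseteq\bdd(B')$ and $x\ind B'$, then $(x,y)$ is linked over $B'$ and $f=\germ(x,y/B')$.
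\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $xy\ind_BB'$, which gives both assertions. If $f(x,y)$, then $(x,y)$ is linked over $B_f$ by Lemma \ref{L:cb}(2), and $f=\germ(x,y/B_f)$ by Facts \ref{F:simple}(2). So (2) follows from (1).
\end{proof}

\begin{df}
A \textbf{word} is a finite nonempty \emph{independent} sequence $w=f_1\cdots f_n$ of germs in which the target of each $f_i$ is the source of $f_{i+1}$. A \textbf{path along $w$} is a sequence of points $(x_0,\ldots,x_n)$ such that $x_0\ind w$ and $f_i(x_{i-1},x_i)$ for all $i$. The \textbf{germ of the path} is $\germ(x_0,x_n/w)$. The \textbf{composite} $[w]$ is the set of germs of paths along $w$.
\end{df}

By Lemma \ref{L:base}, every point on a path along $w$ is independent from $w$. Hence the germ of the path is defined, a segment of the path is a path along the corresponding segment of $w$, and the reversed path is a path along $w^{-1}:=f_n^{-1}\cdots f_1^{-1}$. Note that $[f]=\{f\}$. Note also that if $h\in[w]$ and $h(x,z)$, then after moving $w$ over $B_h$ there is a path along $w$ from $x$ to $z$ with germ $h$.

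\begin{lemma}\label{L:assoc}
\
\begin{enumerate}
\item If $uvw$ is a word, where $u$ and $w$ are allowed to be empty, then
$$[uvw]=\bigcup_{h\in[v]}[uhw].$$
\item Every word has a nonempty composite.
\item If $h\in[fg]$, then $\bdd(fg)=\bdd(fh)=\bdd(gh)$. If moreover $f\ind h$, then $g\in[f^{-1}h]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a path along $uvw$, let $h$ be the germ of its segment along $v$. Deleting the interior points of that segment gives a path along $uhw$, which has the same germ by Lemma \ref{L:base}.

Conversely, let $h\in[v]$, and take a path along $uhw$ whose segment along $h$ is $(x,y)$. Let $x',y'$ be the endpoints of a path along $v$ with germ $h$. Then
$$xy\equiv_{B_h}x'y',\qquad xy\ind_{B_h}uw,\qquad x'y'\ind_{B_h}v,\qquad v\ind_{B_h}uw.$$
By the independence theorem, we may move the first path over $\bdd(uhw)$ and the second over $\bdd(v)$ so that $xy=x'y'$ and $x\ind uvw$. This does not change their germs. Inserting the second path into the first gives a path along $uvw$ with the same germ as the first.

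(2) By (1) and induction, it suffices to treat a word $fg$. Take $f(x,y)$ and $g(y',z)$. Then $y\equiv y'$, $y\ind f$, $y'\ind g$ and $f\ind g$. By the independence theorem over $M$, we may assume that $y=y'$ and $y\ind fg$. Then $(x,y,z)$ is a path.

(3) Let $(x,y,z)$ be a path along $fg$ with germ $h$. Then $(y,z)$ is linked over $fh$, so $\germ(y,z/fh)=\germ(y,z/fg)=g$. Thus $B_g\subseteq\bdd(fh)$, and symmetrically $B_f\subseteq\bdd(gh)$. If $f\ind h$, then $(y,x,z)$ is a path along $f^{-1}h$ with germ $g$.
\end{proof}

\section{The Germs of a Group Configuration}

From now until the end of Section 6, we fix a group configuration $(a,b,c,x,y,z)$ over $A$. In this section, we choose the model $M$ and isolate a class of germs whose composites are well behaved.

Choose realizations $b_1c_1z_1$ and $b_2c_2z_2$ of $\tp(bcz/Aaxy)$ so that these two triples and $bcz$ are independent over $Aaxy$. Each of $b$ and $c$ is independent from $axy$ over $A$, so $b_1c_2\ind_Aabcxyz$. We may therefore fix a model $M$ with
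$$Ab_1c_2\subseteq\dcl(M)\qquad\text{and}\qquad M\ind_Aabcxyz.$$
Let $\bar a,\bar x,\bar y$ be elements interdefinable with $\bdd(Ma)$, $\bdd(Mx)$, $\bdd(My)$ respectively. Set $p:=\tp(\bar x/M)$ and $q:=\tp(\bar y/M)$. After adding a dummy coordinate to $\bar y$, we may assume that $p\neq q$. By Definition \ref{D:config}(4), the germ $\ell_{\bar a}:=\germ(\bar x,\bar y/\bar a)$ has base $\bdd(\bar a)$. For $e\equiv_M\bar a$, let $\ell_e$ be the corresponding conjugate of $\ell_{\bar a}$. Thus $\ell_e(u,v)$ holds if and only if $euv\equiv_M\bar a\bar x\bar y$.

\begin{df}
A \textbf{letter} is a germ of the form $\ell_e$ or $\ell_e^{-1}$. A \textbf{letter word} is a word consisting of letters. A germ is \textbf{admissible} if it belongs to the composite of a letter word. We let $\PP$ be the set of admissible germs with source and target $p$.
\end{df}

Since $p\neq q$, the two forms of letters alternate in a letter word, and letters with the same source have the same form. Inverses of admissible germs are admissible. The parameters $b_1$ and $c_2$ were placed in $M$ for the sake of the next lemma, which plays the role of the blow-up in \cite{BTW2}.

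\begin{lemma}\label{L:two}
The germs in the composite of a letter word of length two all have the same base, and this base is independent from each of the two letters.
\end{lemma}

\begin{proof}
In this proof we do not suppress $M$. We treat a word $\ell_{e'}\ell_{e''}^{-1}$, using $b_1$. The other case follows from the symmetry in Remarks \ref{R:config}(3), using $c_2$.

Let $(u',v,u'')$ be a path along the word, with germ $h$. Take automorphisms $\sigma',\sigma''$ over $M$ sending $\bar a\bar x\bar y$ to $e'u'v$ and to $e''u''v$ respectively. Set
$$a'c'x':=\sigma'(ac_1x),\qquad a''c''x'':=\sigma''(ac_1x).$$
Since $a,c_1\in\dcl(\bar a)$, the elements $a',c',a'',c''$ are determined by $e',e''$ and do not depend on the path. Since $y,z_1\in\dcl(\bar y)$, both automorphisms send $yz_1$ to the same pair $y'z'$. Thus $(a',b_1,c',x',y',z')$ and $(a'',b_1,c'',x'',y',z')$ are group configurations over $A$. Also $M,a',a''$ are independent over $A$, and each of $x',y',x''$ is independent from $Ma'a''$ over $A$.

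Let $C:=\bdd(A\cup\Cb(x'x''/Ma'a''))$. As $u'u''$ and $x'x''$ are interbounded over $M$, we have $B_h=\bdd(MC)$.

\medskip
\noindent\textbf{Claim:} $C=\bdd(Aa'a'')\cap\bdd(Ac'c'')$, and $a'\ind_AC$.

\noindent\textbf{Proof of Claim:} The elements $x',x''$ are interbounded over $Aa'a''$ through $y'$, and over $Ac'c''$ through $z'$. By Lemma \ref{L:cb}(1), $C$ is contained in the intersection. Next, $c''\ind_{Ab_1}a'$ and $c''\ind_Ab_1$ give $c''\ind_Aa'c'$. Since $a'\ind_Ac'$, we obtain $a'\ind_Ac'c''$. Hence $a'\ind_AC$ and $a'\ind_Cc'c''$.

By Lemma \ref{L:cb}(2), $x',x''$ are interbounded over $C$, so $y',x''$ are interbounded over $Ca'$. By Lemma \ref{L:cb}(1),
$$\Cb(x''y'/Aa'')=\Cb(x''y'/Ma'a'')\subseteq\bdd(Ca'),$$
whence $a''\in\bdd(Ca')$. Therefore $a'a''\ind_Cc'c''$, and the intersection is contained in $C$. This proves the claim.

\medskip
By the claim, $B_h$ does not depend on the path. Since $a'C\ind_AM$, the claim also gives $a'\ind_MC$, that is, $e'\ind_MB_h$. Symmetrically, $e''\ind_MB_h$.
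\end{proof}

We now return to suppressing $M$.

\begin{lemma}\label{L:expand}
Suppose that $f_1\cdots f_n$ is a word and that $f_i\in[v_i]$ for words $v_i$. After moving each $v_i$ over $B_{f_i}$, the concatenation $v_1\cdots v_n$ is a word and $[f_1\cdots f_n]\subseteq[v_1\cdots v_n]$.
\end{lemma}

\begin{proof}
Successively move $v_i$ over $B_{f_i}$ to be independent from $v_1\cdots v_{i-1}f_{i+1}\cdots f_n$ over $B_{f_i}$. By transitivity, the sequence $v_1\cdots v_if_{i+1}\cdots f_n$ is then independent. The inclusion follows from Lemma \ref{L:assoc}(1).
\end{proof}

\begin{prop}\label{P:base}
Let $w$ be a word of $n$ admissible germs. Then the members of $[w]$ are admissible and have a common base $B_w$. Moreover, $B_w$ is independent from any tuple of $n-1$ of the entries of $w$.
\end{prop}

\begin{proof}
By Lemma \ref{L:expand}, we may assume that $w=f_1\cdots f_n$ is a letter word. The case $n=1$ is trivial and the case $n=2$ is Lemma \ref{L:two}. Suppose that $n\geq3$, and argue by induction. Take a path along $w$ with germ $h$. Let $k$ and $m$ be the germs of its segments along $f_1\cdots f_{n-1}$ and $f_2\cdots f_n$. Then $h\in[kf_n]\cap[f_1m]$.

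Let $F$ consist of $n-2$ of the letters $f_1,\ldots,f_{n-1}$. By induction, $F,k,f_n$ are independent, so $F\ind hf_n$. In particular $f_1\ind h$, and symmetrically $f_n\ind h$. It follows that $h\ind Ff_n$. Together with the symmetric statement, this proves the independence assertion.

In particular, $h,f_1,f_n$ are independent. By Lemma \ref{L:assoc}(3),
$$B_h=\bdd(f_1h)\cap\bdd(hf_n)=\bdd(f_1m)\cap\bdd(kf_n).$$
By induction, the right-hand side does not depend on the path.
\end{proof}

\begin{cor}\label{C:move}
If $w$ is a word of admissible germs, then moving $w$ over $B_w$ does not change $[w]$.
\end{cor}

\begin{proof}
An automorphism fixing $B_w$ pointwise fixes every germ with base $B_w$.
\end{proof}

The following instance of the independence theorem will be used twice.

\begin{lemma}\label{L:glue}
Let $f,g$ be germs and $x_0$ a point, with $f,g,x_0$ independent, and let $D$ be any set. Let $k_1,k_2$ be letters with $k_1(x_0,y_1)$, $k_2(x_0,y_2)$, $k_1\ind fx_0$ and $k_2\ind gx_0$. Then there are automorphisms $\sigma$ over $\bdd(fx_0)$ and $\tau$ over $\bdd(gx_0)$ such that
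$$\sigma(k_1)=\tau(k_2),\qquad\sigma(y_1)=\tau(y_2),\qquad\sigma(k_1)\ind fgx_0D.$$
\end{lemma}

\begin{proof}
The two letters have the same source. So if $e_1,e_2$ are their parameters, then $e_1y_1\equiv_{x_0}e_2y_2$. We also have $e_1y_1\ind_{x_0}f$, $e_2y_2\ind_{x_0}g$ and $f\ind_{x_0}g$. By the independence theorem over $x_0$ and extension, there is $e^*y^*\ind_{x_0}fgD$ which realizes both $\tp(e_1y_1/\bdd(fx_0))$ and $\tp(e_2y_2/\bdd(gx_0))$. Since $e^*\ind x_0$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:short}
Every $h\in\PP$ belongs to the composite of a letter word of length two, and also to the composite of a letter word of length six.
\end{lemma}

\begin{proof}
Let $\PP_2$ be the set of members of $\PP$ which belong to the composite of a letter word of length two. To prove that $\PP=\PP_2$, it suffices by Lemma \ref{L:assoc}(1) to show that $[fg]\subseteq\PP_2$ for independent $f,g\in\PP_2$.

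Let $(x',x_0,x'')$ be a path along $fg$ with germ $h$. There are letter words $jk_1^{-1}$ and $k_2j'$, and paths $(x',y_1,x_0)$ and $(x_0,y_2,x'')$ along them, with germs $f$ and $g$ respectively. By Lemma \ref{L:two}, $k_1\ind fx_0$ and $k_2\ind gx_0$. Move the first word and path over $\bdd(fx_0)$, and the second over $\bdd(gx_0)$, as in Lemma \ref{L:glue}. This fixes $x'$ and $x''$, so we may assume that $k_1=k_2=:k$, that $y_1=y_2$, and that $k,f,g,x_0$ are independent. Now $B_j\subseteq\bdd(kf)$, $B_{j'}\subseteq\bdd(kg)$ and $j'\ind k$, so $j\ind j'$. Hence $(x',y_1,x'')$ is a path along the word $jj'$. Its germ is $\germ(x',x''/kfg)=h$.

For the second assertion, let $u$ be a letter word of length four from $p$ to $p$ with $u\ind h$. Choose $k\in[u]$ and $g\in[k^{-1}h]\subseteq[u^{-1}h]$. By Proposition \ref{P:base}, $g\in\PP$ and $g\ind u$. By Lemma \ref{L:assoc}, $h\in[kg]\subseteq[ug]$. Now replace $g$ by two letters, using Lemma \ref{L:expand}.
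\end{proof}

\section{Weak Codes for Composites}

In this section, we show that the composites of letter words of length six partition $\PP$, and that the resulting quotient is hyperdefinable. The next lemma combines the two kinds of moves described in the introduction.

\begin{lemma}\label{L:exchange}
Let $w$ be a letter word of length at least three. Let $kv$ be a word of admissible germs, where $k$ is a letter and $v$ is nonempty. Suppose that $[kv]\cap[w]\neq\emptyset$. Then there is a letter word $kw'$, of the same length as $w$, such that
$$[kw']=[w]\qquad\text{and}\qquad[v]\cap[w']\neq\emptyset.$$
\end{lemma}

\begin{proof}
Fix $h\in[kv]\cap[w]$ and a path $(x_0,y_1,\ldots,z_0)$ along $kv$ with germ $h$. Let $m\in[v]$ be the germ of its segment along $v$. Then $k(x_0,y_1)$, $m(y_1,z_0)$ and $h\in[km]$. By Lemma \ref{L:assoc}(3), $B_m\subseteq\bdd(kh)$.

Write $w=g_1g_2r$, where $g_1,g_2$ are letters and $r$ is nonempty. By Corollary \ref{C:move}, we may move $w$ over $B_h$, and so assume that there is a path $(x_0,x_1,x_2,\ldots,z_0)$ along $w$. Let $f\in[g_1g_2]$ be the germ of $(x_0,x_1,x_2)$. Proposition \ref{P:base} gives
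$$f\ind h,\qquad g_1\ind f,\qquad k\ind h,$$
where the first uses that $r$ is nonempty and the last that $v$ is nonempty. As $x_0$ is independent from $w$ and from $kv$, Lemma \ref{L:glue} applies. We obtain automorphisms $\sigma$ over $\bdd(fx_0)$ and $\tau$ over $\bdd(hx_0)$ with
$$k^*:=\sigma(g_1)=\tau(k),\qquad y^*:=\sigma(x_1)=\tau(y_1),\qquad k^*\ind frx_0.$$
Note that $\sigma$ fixes $x_2$ and that $\tau$ fixes $z_0$. Set $g^*:=\sigma(g_2)$ and $w^*:=k^*g^*r$. Thus $\sigma$ is applied to the first two letters of $w$ only.

\medskip
\noindent\textbf{Claim 1:} $w^*$ is a word, $(x_0,y^*,x_2,\ldots,z_0)$ is a path along it, and $[w^*]=[w]$.

\noindent\textbf{Proof of Claim 1:} The germ $f$, the entries of $r$, and $x_0$ are independent, and $k^*$ is independent from all of them together. So $k^*f\ind rx_0$. Applying $\sigma$ to $g_1\ind g_2$ and to $\bdd(g_1g_2)=\bdd(g_1f)$, we get $k^*\ind g^*$ and $\bdd(k^*g^*)=\bdd(k^*f)$. Hence $w^*$ is a word and $x_0\ind w^*$. Applying $\sigma$ also gives $k^*(x_0,y^*)$ and $g^*(y^*,x_2)$, so the given sequence is a path. Finally, $[k^*g^*]=[g_1g_2]$ by Corollary \ref{C:move}. By Lemma \ref{L:assoc}(1),
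$$[w^*]=\bigcup_{j\in[k^*g^*]}[jr]=\bigcup_{j\in[g_1g_2]}[jr]=[w].$$

\noindent\textbf{Claim 2:} $\tau(m)\in[g^*r]$.

\noindent\textbf{Proof of Claim 2:} We have $\tau(m)(y^*,z_0)$. By Claim 1, $h\in[w^*]$, so $B_{\tau(m)}\subseteq\bdd(k^*h)\subseteq\bdd(w^*)$. Also $y^*\ind w^*$, since $y^*$ lies on a path along $w^*$. By Lemma \ref{L:base},
$$\tau(m)=\germ(y^*,z_0/w^*)=\germ(y^*,z_0/g^*r)\in[g^*r].$$

Now set $w':=\tau^{-1}(g^*r)$, so that $kw'=\tau^{-1}(w^*)$. As $\tau$ fixes $B_h=B_{w^*}$ pointwise, Corollary \ref{C:move} and Claim 1 give $[kw']=[w]$. By Claim 2, $m\in[v]\cap[w']$.
\end{proof}

\begin{rmk}
The shape of this argument was suggested by a fact about triangulations of $3$-manifolds: a pair of tetrahedra glued along two faces can be inserted or removed by $2$--$3$ moves and their inverses \cite[Section 1.2]{M}. Lemma \ref{L:glue} plays the role of the $3$--$2$ move.
\end{rmk}

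\begin{cor}\label{C:absorb}
Let $v=k_1\cdots k_nm$ be a word, where $n\geq0$, the $k_i$ are letters and $m$ is admissible. Let $w$ be a letter word of length at least $n+2$. If $[v]$ meets $[w]$, then $[v]\subseteq[w]$.
\end{cor}

\begin{proof}
We use induction on $n$. If $n=0$, then $[v]$ is a singleton. Otherwise write $v=k_1v'$. Lemma \ref{L:exchange} gives $w'$ with $[k_1w']=[w]$ and $[v']\cap[w']\neq\emptyset$. By induction $[v']\subseteq[w']$, and so $[k_1v']\subseteq[k_1w']$ by Lemma \ref{L:assoc}(1).
\end{proof}

Let $W$ be the set of letter words of length six from $p$ to $p$. The point of the next theorem is that the length of $v$ is arbitrary.

\begin{thm}\label{T:partition}
Let $v$ be a letter word from $p$ to $p$, and let $w\in W$. If $[v]$ meets $[w]$, then $[v]\subseteq[w]$. Consequently, the sets $[w]$ with $w\in W$ form a partition of $\PP$.
\end{thm}

\begin{proof}
We use induction on the length of $v$, which is even. If it is at most four, then Corollary \ref{C:absorb} applies. Otherwise write $v=uv'$, where $u$ has length four. Then
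$$[v]=\bigcup_{m\in[v']}[um].$$
By Corollary \ref{C:absorb}, each $[um]$ is contained in $[w]$ or is disjoint from it. By hypothesis, at least one of them is contained in $[w]$.

Fix $k\in[u]$. By Lemmas \ref{L:short} and \ref{L:expand}, there is a letter word $u_0$ of length two such that $k\in[u_0]$ and $u_0v'$ is a word. For every $m\in[v']$ we have
$$\emptyset\neq[km]\subseteq[um]\cap[u_0v'].$$
Hence $[u_0v']$ meets $[w]$. As $u_0v'$ is shorter than $v$, it follows that $[u_0v']\subseteq[w]$. But then every $[um]$ meets $[w]$, so $[v]\subseteq[w]$.

In particular, the composites of two members of $W$ are equal or disjoint. They cover $\PP$ by Lemma \ref{L:short}.
\end{proof}

We represent a letter word with source $p$ by the tuple of parameters of its letters. Then $W$ is the set of independent $6$-tuples of realizations of $\tp(\bar a)$, which is type-definable by Facts \ref{F:simple}(3). For letter words $v,w$, write $v\asymp w$ if there are points $x',z'$ with $x'\ind vw$ which are the endpoints both of a path along $v$ and of a path along $w$. For words of fixed lengths, this relation is type-definable by the same fact.

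\begin{lemma}\label{L:agree}
If $v\asymp w$, then $[v]$ meets $[w]$. Conversely, if $h\in[v]\cap[w]$ and $v\ind_{B_h}w$, then $v\asymp w$.
\end{lemma}

\begin{proof}
If $x',z'$ witness that $v\asymp w$, then $\germ(x',z'/vw)\in[v]\cap[w]$ by Lemma \ref{L:base}. For the converse, take paths along $v$ and $w$ with germ $h$. Their pairs of endpoints have the same type over $B_h$, and are independent over $B_h$ from $v$ and from $w$ respectively. Amalgamate these pairs by the independence theorem over $B_h$.
\end{proof}

Let $E$ be the equivalence relation $[w]=[w']$ on $W$, and let $X:=W/E$. For $h\in\PP$, let $\hat h\in X$ be the class of any $w\in W$ with $h\in[w]$. The following corollary says that $B_h$ is a weak code for $\hat h$, in the sense of \cite[Section 4]{EG} with hyperimaginaries in place of real tuples.

\begin{cor}\label{C:code}
The relation $E$ is type-definable, so $X$ is hyperdefinable. For every $h\in\PP$, we have $\hat h\in\dcl(B_h)$ and $B_h\subseteq\bdd(\hat h)$.
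\end{cor}

\begin{proof}
We claim that $wEw'$ if and only if there is $w''\in W$ with $w\asymp w''\asymp w'$. The condition is sufficient by Lemma \ref{L:agree} and Theorem \ref{T:partition}. If $wEw'$, choose $w''\equiv_{B_w}w$ with $w''\ind_{B_w}ww'$. Then $[w'']=[w]$ by Corollary \ref{C:move}, and Lemma \ref{L:agree} gives $w\asymp w''\asymp w'$.

An automorphism fixing $B_h$ pointwise fixes $h$, and hence $\hat h$. An automorphism fixing $\hat h$ preserves the corresponding composite, and hence fixes its common base $B_h$ setwise. So the elements of $B_h$ have bounded orbits over $\hat h$.
\end{proof}

\section{The Group Configuration Theorem}

In this section, we construct first the group and then the stabilizer of a point, and we compare the resulting action with the given configuration.

\begin{prop}\label{P:group}
There is a group $G$, hyperdefinable over $M$, whose set of generic elements can be identified hyperdefinably with $X$ in such a way that $\hat h=\hat f\cdot\hat g$ whenever $f,g\in\PP$ are independent and $h\in[fg]$.
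\end{prop}

\begin{proof}
By Lemma \ref{L:expand} and Theorem \ref{T:partition}, the map $h\mapsto\hat h$ is constant on the composite of any word of admissible germs from $p$ to $p$. By Corollary \ref{C:code}, members of $\PP$ are independent exactly when their images in $X$ are.

Given independent $\xi,\eta\in X$, choose $f,g\in\PP$ with $\hat f=\xi$ and $\hat g=\eta$, and set $\xi*\eta:=\hat h$ for $h\in[fg]$. By Lemma \ref{L:expand}, there are representatives $w,w'\in W$ of $\xi,\eta$ such that $ww'$ is a word. For any such representatives, every choice of $f,g$ satisfies $[fg]\subseteq[ww']$, so $*$ is well defined. By Lemma \ref{L:agree} and Corollary \ref{C:move}, a triple $(\xi,\eta,\zeta)$ lies in the graph of $*$ if and only if it has representatives $w,w',w''\in W$ such that $ww'$ is a word and $ww'\asymp w''$. Hence the graph is type-definable.

We check the hypotheses of Fact \ref{F:chunk}. The first is Proposition \ref{P:base}. For the second, if $f,g,k\in\PP$ are independent, then by Lemma \ref{L:assoc}(1) both $(\hat f*\hat g)*\hat k$ and $\hat f*(\hat g*\hat k)$ are images of members of $[fgk]$. For the third, let $f,h\in\PP$ be independent and choose $g\in[f^{-1}h]$. Then $g$ is independent from each of $f$ and $h$, and $h\in[fg]$ by Lemma \ref{L:assoc}(3). So $\hat f*\hat g=\hat h$. The other side is symmetric.
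\end{proof}

In the last step of this proof we also have $\hat g=\widehat{f^{-1}}\cdot\hat h$, so $\widehat{f^{-1}}=\hat f^{-1}$. For $\alpha\in G$ and realizations $u,v$ of $p$, we write $R(\alpha,u,v)$ if there is $k\in\PP$ with $\hat k=\alpha$ and $k(u,v)$. Equivalently, some representative of $\alpha$ in $W$ has a path from $u$ to $v$. Thus $R$ is type-definable. The following properties are immediate from the definitions and Proposition \ref{P:group}.
\begin{enumerate}
\item[(R1)] If $R(\alpha,u,v)$, then $\alpha$ is generic, $(u,v)$ is linked over $\alpha$, and $R(\alpha^{-1},v,u)$.
\item[(R2)] If $R(\alpha,u,v)$, $R(\beta,v,v')$, and $\alpha,\beta,u$ are independent, then $R(\alpha\cdot\beta,u,v')$.
\item[(R3)] For any $u\models p$ and any set $D$, there are $\alpha,v$ with $R(\alpha,u,v)$ and $\alpha\ind Du$.
\end{enumerate}

\begin{lemma}\label{L:stab}
Let $o\models p$ and set
$$H:=\{\alpha'\cdot\alpha^{-1}\ |\ R(\alpha,o,v)\text{ and }R(\alpha',o,v)\text{ for some }v\}.$$
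Then $H$ is a subgroup of $G$ which is hyperdefinable over $o$. If $R(\alpha,o,v)$, then $o\ind v$, and $v$ is interbounded over $o$ with the coset $H\cdot\alpha$.
\end{lemma}

\begin{proof}
The set $H$ is hyperdefinable over $o$, contains the identity, and is closed under inversion.

\medskip
\noindent\textbf{Claim:} If $s\in H$, $R(\gamma,o,v')$ and $\gamma\ind so$, then $R(s\cdot\gamma,o,v')$.

\noindent\textbf{Proof of Claim:} Choose $\alpha,v$ with $R(\alpha,o,v)$ and $R(s\cdot\alpha,o,v)$. By extension, we may assume that $\gamma\ind so\alpha$. Set $\beta:=\alpha^{-1}\cdot\gamma$. As $\alpha,\gamma,v$ are independent, (R1) and (R2) give $R(\beta,v,v')$. Since $\beta$ is generic over $so\alpha$, the elements $s\cdot\alpha$, $\beta$, $o$ are independent. Another application of (R2) proves the claim.

\medskip
Given $s,s'\in H$, choose $\gamma,v'$ with $R(\gamma,o,v')$ and $\gamma\ind ss'o$. Then $(s\cdot\gamma)\ind ss'o$ as well. Applying the claim twice gives $R(s'\cdot s\cdot\gamma,o,v')$, so $s'\cdot s\in H$. Thus $H$ is a subgroup.

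Now suppose that $R(\alpha,o,v)$. By Lemma \ref{L:short}, there is a path $(o,y',v)$ along a letter word of length two. The two letters and $y'$ are independent, so $o\ind_{y'}v$. Moreover $o\ind y'$, because $\bar x\ind\bar y$. Hence $o\ind v$.

Let $e$ be the coset $H\cdot\alpha$, viewed as a hyperimaginary over $o$. By the definition of $H$, we have $e\in\dcl(ov)$. Choose $\alpha'\equiv_{oe}\alpha$ with $\alpha'\ind_{oe}\alpha$, and let $s$ be generic in $H$ over $o\alpha\alpha'$. As $\alpha'\cdot\alpha^{-1}\in H$, the element $t:=s\cdot\alpha'\cdot\alpha^{-1}$ is also generic in $H$ over $o\alpha\alpha'$. So $\alpha\ind to$, and the claim gives $R(s\cdot\alpha',o,v)$. Therefore $v\in\bdd(o\alpha)\cap\bdd(os\alpha')$. Since $s\alpha'\ind_{oe}\alpha$, we conclude that $v\in\bdd(oe)$.
\end{proof}

Suppose that a group $G$ acts transitively on the right on a set $\Omega$, all hyperdefinably over a model $N$. We call $u\in\Omega$ \emph{generic} if $u=u_0\cdot\alpha$ for some $u_0\in\Omega\cap\dcl(N)$ and some $\alpha\in G$ generic over $N$.

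\begin{thm}\label{T:main}
Let $T$ be simple and let $(a,b,c,x,y,z)$ be a group configuration over $A$. Then there are:
\begin{itemize}
\item a model $N$ with $A\subseteq\dcl(N)$ and $N\ind_Aabcxyz$,
\item a group $G$ and a faithful transitive right action of $G$ on a set $\Omega$, all hyperdefinable over $N$, and
\item generic elements $\beta,\gamma\in G$ and $u\in\Omega$, independent over $N$,
\end{itemize}
such that $(a,b,c,x,y,z)$ is interbounded over $N$, term by term, with
$$(\beta,\ \gamma,\ \beta\cdot\gamma,\ u,\ u\cdot\beta,\ u\cdot\beta\cdot\gamma).$$
\end{thm}

\begin{proof}
We work over the model $M$ of Section 4, and replace $a,x,y$ by $\bar a,\bar x,\bar y$. Let $G$ be the group of Proposition \ref{P:group}.

We begin with the group elements. Choose realizations $a'c'x'$ and $a''c''x''$ of $\tp(acx/byz)$ so that these two triples and $acx$ are independent over $byz$. Then $a,a',a'',b,y$ are independent, and so are $a,a',c'',b,y$. Let $D:=aa'a''b$. Each of $x,x',x'',y,z$ is independent from $D$. Set
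$$f:=\germ(x,x'/D),\qquad g:=\germ(x',x''/D),\qquad h:=\germ(x,x''/D).$$
The paths through $y$ show that $f\in[\ell_a\ell_{a'}^{-1}]$ and $g\in[\ell_{a'}\ell_{a''}^{-1}]$. By Lemmas \ref{L:assoc}(3) and \ref{L:two}, the bases of $f$ and $g$ are each independent from $a'$, and are interbounded over $a'$ with $a$ and $a''$ respectively. As $a,a',a'',c''$ are independent, it follows that $f,g,a',c''$ are independent. In particular, $(x,x',x'')$ is a path along $fg$, and $h\in[fg]$. Set $\beta:=\hat f$ and $\gamma:=\hat g$, so that $\hat h=\beta\cdot\gamma$.

Over $a'c''$, the element $\beta$ is interbounded with $a$, and $\gamma$ is interbounded with $a''$ and hence with $b$. The points $x,x''$ are interbounded over $cc''$ through $z$, so $B_h\subseteq\bdd(cc'')$. Conversely, $x,z$ are interbounded over $hc''$ through $x''$. Thus $\Cb(xz/c)=\Cb(xz/D)\subseteq\bdd(hc'')$, and $c\in\bdd(hc'')$. So $\beta\cdot\gamma$ is interbounded with $c$ over $c''$. Note also that $x'$ is interbounded with $y$ over $a'$, and $x''$ with $z$ over $c''$.

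We turn to the action. By (R1) and (R3), choose $\alpha,o$ with $R(\alpha,o,x)$ and $\alpha\ind Dx$. Then $o\ind_xD$, and $o\ind x$ by Lemma \ref{L:stab}, so $o\ind Dx$. It follows that $oa'c''\ind abcxyz$. Since $x\ind\alpha D$, we also have $o\ind\alpha D$, so $\alpha,\beta,\gamma,o,a',c''$ are independent. Choose a model $N\supseteq M$ with $oa'c''\in\dcl(N)$ and $N\ind_{oa'c''}\alpha Dx$. Then $N\ind_Aabcxyz$, and $\alpha,\beta,\gamma$ are independent and generic over $N$.

Let $H$ be as in Lemma \ref{L:stab}, let $\Omega$ be the set of right cosets of $H$ in $G$, and let $u:=H\cdot\alpha$. By (R2), we have $R(\alpha\cdot\beta,o,x')$ and $R(\alpha\cdot\beta\cdot\gamma,o,x'')$. By Lemma \ref{L:stab}, the elements $u$, $u\cdot\beta$, $u\cdot\beta\cdot\gamma$ are interbounded over $o$ with $x,x',x''$ respectively. Hence they are interbounded over $N$ with $x,y,z$.

It remains to make the action faithful. We now work over $N$. Let $I$ be an infinite Morley sequence in $\tp(u/\bdd(\beta))$; then $I\ind\beta$. By Definition \ref{D:config}(4), $\beta$ is bounded over $\Cb(u,u\cdot\beta/\beta)$, so $\beta\in\bdd(I,I\cdot\beta)$ by Facts \ref{F:simple}(2). Let $K$ be the pointwise stabilizer of $I$ in $G$. We claim that every $s\in K$ is bounded over $I$. After moving $s$ over $I$, we may assume that $\beta$ is generic over $Is$, so that $(s\cdot\beta)\ind Is$. On the other hand, $I\cdot\beta=I\cdot(s\cdot\beta)$, so $\beta$ and hence $s$ belong to $\bdd(I,s\cdot\beta)$. Thus $s\in\bdd(I)$, as claimed.

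The kernel $K_0$ of the action is the intersection of the small set $K$ with the stabilizers of the points of $\Omega$, and a small number of these stabilizers suffices. So $K_0$ is hyperdefinable; being invariant, it is hyperdefinable over $N$. Since $K_0$ is bounded, every element of $G$ is interbounded with its image in $G/K_0$, and generic elements have generic images. Replacing $G$ by $G/K_0$ completes the proof.
\end{proof}

\section{One-based Theories}

In this section, we apply Theorem \ref{T:main} in the linear case. Recall that $T$ is \textbf{one-based} (or modular) if any two sets $B,C$ of hyperimaginaries are independent over $\bdd(B)\cap\bdd(C)$. It is \textbf{trivial} if, over any set, three pairwise independent elements are independent. The implication from nontriviality to a group was obtained for $\omega$-categorical theories in \cite{dPK} (see also \cite{TW}), and under $4$-amalgamation in \cite{dPKM}. The way in which we produce the configuration is standard.

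\begin{cor}\label{C:onebased}
A one-based simple theory is nontrivial if and only if it has an unbounded hyperdefinable group.
\end{cor}

\begin{proof}
Every element of a hyperdefinable group is a product of two generic elements, so the generic elements of an unbounded group are unbounded. If $g,h$ are independent generic elements of such a group, then $g,h,g\cdot h$ witness nontriviality.

Conversely, suppose that $a_0,b_0,c_0$ are pairwise independent but not independent over $A$. We work over $A$. Choose $a,b,c$ interdefinable with
$$\bdd(a_0)\cap\bdd(b_0c_0),\qquad\bdd(b_0)\cap\bdd(a_0c_0),\qquad\bdd(c_0)\cap\bdd(a_0b_0)$$
respectively. They are pairwise independent, and they are unbounded by one-basedness. From $b_0\ind_ba_0c_0$ we get $a\in\bdd(bc_0)$, and then $c_0\ind_ca_0b_0$ gives $a\in\bdd(bc)$. Likewise $b\in\bdd(ac)$ and $c\in\bdd(ab)$.

Choose $yx\equiv_abc$ with $yx\ind_abc$. Then $x\ind y$, each of $x,y$ is independent from $abc$, and each of $a,x,y$ is bounded over the other two. Hence each of $b,y,c,x$ is bounded over the other three. Let $z$ be interdefinable with $\bdd(by)\cap\bdd(cx)$, so that $by\ind_zcx$. It follows that each of $b,y,z$ is bounded over the other two, and that the same holds for $c,x,z$. Since $b\ind cx$, we have $z\ind b$. Since $y\ind abc$, we have $z\ind_babc$. Thus $z\ind abc$. Finally, condition (4) of Definition \ref{D:config} holds because $a\in\bdd(xy)$, $b\in\bdd(yz)$ and $c\in\bdd(xz)$.

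So $(a,b,c,x,y,z)$ is a group configuration over $A$. The group given by Theorem \ref{T:main} is unbounded, since $a\notin\bdd(N)$.
\end{proof}

The relation $E$ of Section 5 lives on a partial type. Eliminating each hyperimaginary separately therefore does not immediately turn $X$ into a type-definable set, and our argument leaves the following question unanswered.

\begin{question}
Does every nontrivial one-based theory of SU-rank one interpret an infinite group?
\end{question}

\end{document}
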